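\documentclass[11pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\operatorname{\mathbb{E}}}
\renewcommand{\P}{\operatorname{\mathbb{P}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\opt}{\operatorname{opt}}
\newcommand{\meas}{\texttt{measure}}
\newcommand{\test}{\texttt{test}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\title{Differentially Private Adaptive Linear Queries\\ at Nearly the Offline Error}
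\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When linear queries are known in advance, the least error with which they can be answered under differential privacy is well understood. This paper shows that nearly the same error is attainable when each query is chosen after the previous answers have been seen. We give a single $(\eps,\delta)$-differentially private mechanism that needs no prior information about the queries. For counting queries, its error is within a polylogarithmic factor of that of the best offline mechanism designed for the sequence actually asked, at every database size. This answers the question of Bun, Steinke, and Ullman on adaptive versus non-adaptive statistical queries, up to factors polylogarithmic in the size of the universe and the number of queries. The mechanism privately detects directions in which its Gaussian noise is large and redraws the noise in those directions only. An energy identity and a backward submartingale show that a logarithmic number of layers of noise is enough, whatever the analyst does.
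\end{abstract}

\section{Introduction}
\label{sec:intro}

An analyst exploring a sensitive database seldom knows all of her questions at the outset. One table suggests the next, and a surprising count leads to a closer look at a subpopulation. A system that offers differential privacy \cite{DMNS} therefore has to answer queries one at a time. It must also stay accurate when later queries depend on the noise in earlier answers.

The basic queries in this setting are linear. A database of at most $n$ records from a universe $[N]=\{1,\ldots,N\}$ is represented by its histogram $x\in\mathbb{Z}_{\ge0}^N$. A \emph{linear} (or \emph{statistical}) \emph{query} is a vector $q\in[-1,1]^N$, and its true answer is $\ip{q}{x}$. It is a \emph{counting query} if $q\in\{0,1\}^N$. When all $T$ queries are given at once, noise can be correlated across them, and mechanisms of this kind are nearly optimal for every individual workload \cite{LHRMM,HT,NTZ,Nikolov,ENU}. For adaptively chosen queries, the standard tools are independent noise and private multiplicative weights \cite{HR}. Their errors are about $\sqrt T$ and $\sqrt n$, even on workloads whose offline error is polylogarithmic.

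Bun, Steinke, and Ullman \cite{BSU} distinguished three models. In the \emph{offline} model, the mechanism sees all queries before it answers. In the \emph{online} model, the sequence is fixed beforehand but revealed one query at a time. In the \emph{adaptive} model, each query may depend on the earlier answers. They separated the first two models by statistical queries over a universe of exponential size, and the last two by search queries. They left open whether statistical queries are harder in the adaptive model than in the online model.

We prove that, for statistical queries, all three models have the same error up to polylogarithmic factors in $N$, $T$, and $1/\delta$. The comparison holds sequence by sequence and at every database size. Our mechanism, called AdaptiveRelease (Algorithm~\ref{alg:main}), has two main components:
\begin{enumerate}
\item a form of the Gaussian mechanism that stays accurate when the analyst aims her queries at its noise; and
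\item a deterministic online factorization of the queries, whose cost is controlled by the subdeterminants that also bound the offline error from below.
\end{enumerate}

The next two subsections describe the ideas and state the results. Section~\ref{sec:resample} builds the first component, and Section~\ref{sec:accuracy} proves that it is accurate. Section~\ref{sec:factor} builds the second. Section~\ref{sec:main} puts them together, and Section~\ref{sec:discussion} lists what remains open. Throughout, logarithms are natural unless a base is shown, $C$ denotes a universal constant, and
\[
N\ge2,\qquad 0<\eps\le1,\qquad 0<\delta\le\eps/100,\qquad 0<\beta<1,\qquad \eps n\ge1 .
\]

\subsection{Making the Gaussian mechanism adaptive}

Consider first a private vector $x\in\R^d$ that one individual can change by at most $1$ in Euclidean norm. The Gaussian mechanism adds independent $\mathcal N(0,\sigma^2)$ noise to each coordinate. The noisy vector answers any $T$ fixed unit-norm queries with error about $\sigma\sqrt{\log T}$. Adaptivity destroys this guarantee. An analyst who knows $x$ can ask for the $d$ coordinates and then ask the unit vector parallel to the noise, on which the error is about $\sigma\sqrt d$. Redrawing all the noise whenever this happens would soon exhaust the privacy budget.

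Our remedy is to redraw the noise in the offending direction only. We sort directions into mutually orthogonal \emph{layers}, and move a direction up one layer each time its noise is redrawn. The directions that enter a given layer are orthonormal, so together they cost about as much privacy as one run of the Gaussian mechanism. A direction leaves a layer only if it carries far more than the average share of that layer's noise. Hence at most half as many directions leave a layer as enter it, and few layers are ever used.

\begin{theorem}\label{thm:euclid}
Call $x,x'\in\R^d$ neighbors if $\|x-x'\|_2\le1$, and let $L=\lfloor\log_2\min\{d,T\}\rfloor+2$. There is an $(\eps,\delta)$-differentially private mechanism with the following property. For every $x$ and every analyst who chooses $q_1,\ldots,q_T\in\R^d$ adaptively, with probability at least $1-\beta$ the answers satisfy
\[
|a_t-\ip{q_t}{x}|\le C\,\|q_t\|_2\,\frac{\sqrt{L\log(1/\delta)\,(L+\log(1/\delta))}}{\eps}\,\log\frac{TL}{\beta}
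\qquad\text{for all }t\le T.
\]
\end{theorem}

Here and below, the analyst may know $x$ and may be computationally unbounded.

\subsection{Matching the offline error}

We return to histograms. Two histograms are neighbors if $\|x-x'\|_1\le1$. For a matrix $Q$ whose rows are queries, let $\opt(Q)$ be the infimum of those $\alpha$ for which some $(\eps,\delta)$-differentially private mechanism $\mathcal M$, designed with knowledge of $Q$, satisfies
\[
\P\big(\|\mathcal M(x)-Qx\|_\infty\le\alpha\big)\ge0.95\qquad\text{whenever }\|x\|_1\le n .
\]
We compare our mechanism with $\opt(Q)$ through a truncated form of the determinant bound of Lov\'asz, Spencer, and Vesztergombi \cite{LSV}.

\begin{definition}
For an integer $s\ge1$, let $\Delta_s(Q)$ be the maximum of $|\det A|^{1/k}$ over all $1\le k\le s$ and all $k\times k$ submatrices $A$ of $Q$.
\end{definition}

Write $Q_t$ for the matrix with rows $q_1,\ldots,q_t$. In the adaptive model this matrix is random.

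\begin{theorem}\label{thm:main}
Let $s=\lfloor\eps n\rfloor$. AdaptiveRelease is $(\eps,\delta)$-differentially private. For every database of at most $n$ records and every analyst who chooses $q_1,\ldots,q_T\in[-1,1]^N$ adaptively, with probability at least $1-\beta$ its answers satisfy
\[
|a_t-\ip{q_t}{x}|\le C(\log N)^{7/2}\,\log\frac1\delta\,\log\frac{TN}{\beta}\cdot\frac{\max\{1,\Delta_s(Q_t)\}}{\eps}
\qquad\text{for all }t\le T .
\]
\end{theorem}

The same quantity limits every offline mechanism.

\begin{theorem}\label{thm:lower}
With $s=\lfloor\eps n\rfloor$, every query matrix $Q$ satisfies $\opt(Q)\ge\Delta_s(Q)/(500\,\eps)$.
\end{theorem}

Theorem~\ref{thm:lower} is a variant of known discrepancy and spectral lower bounds \cite{MN,NTZ,Nikolov}; a short proof is in the appendix. A nonzero matrix of counting queries has $\Delta_s\ge1$, so the two theorems give the following.

\begin{corollary}\label{cor:opt}
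In the setting of Theorem~\ref{thm:main}, with probability at least $1-\beta$,
\[
|a_t-\ip{q_t}{x}|\le C(\log N)^{7/2}\,\log\frac1\delta\,\log\frac{TN}{\beta}\cdot\max\{\opt(Q_t),1/\eps\}
\qquad\text{for all }t\le T .
\]
For nonzero counting queries, the maximum can be replaced by $\opt(Q_t)$.
\end{corollary}

An online mechanism can also be run offline. So if every fixed sequence of $T$ counting queries from some family can be answered online with error $\alpha$, then every adaptive sequence from that family can be answered with error $\alpha$ times a polylogarithmic factor. The first separation in \cite{BSU} shows that the dependence on $N$ cannot be dropped from a comparison with the offline model.

The closest earlier work is that of Nikolov, Tang, and Ullman \cite{NTU}. They introduced online matrix factorization and used it to match the offline factorization mechanism, up to logarithmic factors, for query sequences that are \emph{fixed in advance}. That mechanism has error about $\gamma_2(Q)/\eps$. Here $\gamma_2(Q)$ is the minimum, over factorizations $Q=FR$, of the largest row norm of $F$ times the largest column norm of $R$. Theorem~\ref{thm:main} attains this benchmark for adaptive queries, because $\Delta_s(Q)\le\gamma_2(Q)$. Indeed, if a $k\times k$ matrix factors as $A=FR$, then $|\det A|^{1/k}$ is at most the mean singular value of $A$, which is at most $\|F\|_{\mathrm F}\|R\|_{\mathrm F}/k$.

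Several other tools do apply to adaptive queries, but to our knowledge none gives a guarantee of this kind. Iterative constructions \cite{HR,GRU} have error polynomial in $n$. Individual privacy filters \cite{FZ} help when each record is involved in few queries. Privately aggregating independent copies of a non-adaptive algorithm \cite{HKMMS} takes about $\sqrt T$ copies, and so loses a power of $T$. For tasks with high-dimensional outputs, adaptivity is known to be much more costly \cite{BSU,BGW}.

\section{The Resample Procedure}
\label{sec:resample}

This section fixes the privacy model, describes the two ways in which our mechanisms read the data, and then presents the procedure behind Theorem~\ref{thm:euclid}.

\subsection{Preliminaries on interactive privacy}

An interactive mechanism holds a database $x$. In round $t$ it receives $q_t$ from the analyst and returns $a_t$. The \emph{transcript} is the list of all messages exchanged, and $\P_x$ denotes its law.

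\begin{definition}[Differential privacy \cite{DMNS,DKMMN}]
An interactive mechanism is $(\eps,\delta)$-differentially private if, for every analyst, every pair of neighbors $x,x'$, and every event $\mathcal E$,
\[
\P_x(\mathcal E)\le\ee^{\eps}\P_{x'}(\mathcal E)+\delta .
\]
\end{definition}

It suffices to check this for deterministic analysts, since one can condition on the analyst's coins. We include in the transcript the result of every access to the data. The internal state of each mechanism below is then a function of the transcript, and need not be hidden.

\subsection{Measurements and tests}

Fix a noise scale $\sigma>0$ and a threshold $\Lambda\ge16$. For a vector $f$ and a number $h$, define two operations, each of which uses fresh randomness.
\begin{itemize}
\item $\meas(f)$ returns $\ip fx+\xi$, where $\xi\sim\mathcal N(0,\sigma^2)$.
\item $\test(f,h)$ puts $z=\ip fx-h$ and returns $\zeta=0$, $+1$, or $-1$ with probabilities proportional to $1$, $\ee^{z/\sigma-\Lambda}$, and $\ee^{-z/\sigma-\Lambda}$, respectively.
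\end{itemize}
A test \emph{misfires} if $\zeta\ne0$ and $\zeta z<\Lambda\sigma/2$, or if $\zeta=0$ and $|z|>3\Lambda\sigma/2$. An outcome that would be a misfire has probability at most $\ee^{-\Lambda/2}$. Therefore, whatever has happened before,
\begin{equation}\label{eq:misfire}
\P(\text{the test misfires})\le3\ee^{-\Lambda/2}.
\end{equation}

An operation is \emph{charged} if it is a measurement, or a test that returns $\zeta\neq0$. Only charged operations count toward the privacy loss, and their costs add in squares.

\begin{lemma}\label{lem:privacy}
Suppose that a mechanism reads the data through a bounded number of measurements and tests, and that all its other actions are functions of the transcript. Fix $x,x'$, and suppose that on every possible transcript
\[
|\ip{f}{x-x'}|\le1\ \text{ for each operation},\qquad
\sum_{\textnormal{charged operations}}\ip{f}{x-x'}^2\le B .
\]
If
\begin{equation}\label{eq:sigma}
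\sigma=\frac{8}{\eps}\sqrt{\log(1/\delta)\,\big(B+\log(1/\delta)\big)},
\end{equation}
then $\P_x(\mathcal E)\le\ee^\eps\P_{x'}(\mathcal E)+\delta$ for every analyst and every event $\mathcal E$.
\end{lemma}

The proof is in the appendix. Paying only for tests that fire is the idea of the sparse vector technique \cite{DNRRV} and of its refinements \cite{KMS,CL}. Adding squared sensitivities separately for each pair of neighbors is the idea of individual filters \cite{FZ}. Lemma~\ref{lem:privacy} combines the two.

\subsection{Developing Resample}

Resample (Algorithm~\ref{alg:resample}) maintains an estimate $\hat y$ of $Rx$. The matrix $R$ is public, and at most $D$ rows are appended to it over time. The space containing $Rx$ is split into orthogonal layers $H_1,\ldots,H_L$, and $\Pi_\ell$ denotes the orthogonal projection onto the current $H_\ell$. When a row is appended, all existing vectors are padded with a zero coordinate.

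\begin{algorithm}[ht]
\caption{The Resample Procedure}\label{alg:resample}
\begin{algorithmic}[1]
\REQUIRE row bound $D$ and parameters $\sigma,\Lambda$
\STATE set $L=\lfloor\log_2D\rfloor+2$; start with no rows and $H_1=\cdots=H_L=\{0\}$
\item[] \textbf{To append a row $f$:}
\STATE add $f$ to $R$, and add the new coordinate direction to $H_1$
\STATE set the new coordinate of $\hat y$ to $\meas(f)$
\item[] \textbf{To estimate $\ip v{Rx}$:}
\FOR{$\ell=1$ to $L-1$}
\IF{$\Pi_\ell v\ne0$}
\STATE set $w=\Pi_\ell v/\|\Pi_\ell v\|_2$
\IF{$\test(R^\top w,\ip w{\hat y})\ne0$}
\STATE replace $H_\ell$ by $H_\ell\cap w^\perp$, and $H_{\ell+1}$ by $H_{\ell+1}\oplus\R w$
\STATE replace $\hat y$ by $\hat y+\big(\meas(R^\top w)-\ip w{\hat y}\big)w$
\ENDIF
\ENDIF
\ENDFOR
\STATE return $\ip v{\hat y}$
\end{algorithmic}
\end{algorithm}

We say that a new coordinate direction \emph{enters} layer $1$. When a test fires, we say that $w$ \emph{leaves} layer $\ell$ and \emph{enters} layer $\ell+1$.

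\subsection{Bounding the privacy cost}

\begin{lemma}\label{lem:charge}
Consider any run of Resample, and let $R$ be its final matrix. If $\|R(x-x')\|_2\le1$, then each operation has $|\ip f{x-x'}|\le1$, and the sum of $\ip f{x-x'}^2$ over the charged operations is at most $2L-1$.
\end{lemma}

\begin{proof}
Each operation has $f=R^\top w$ for a unit vector $w$, which gives the first claim.

The space $H_\ell\oplus\cdots\oplus H_L$ changes only when a direction enters layer $\ell$. That direction is orthogonal to the space just before it enters, and belongs to the space ever after. Hence the directions entering layer $\ell$ are orthonormal. By Bessel's inequality, the sum of $\ip w{R(x-x')}^2$ over them is at most $1$. An entry into layer $1$ comes with one charged operation, an entry into a later layer comes with two, and there are no other charged operations.
\end{proof}

\section{Proving Accuracy by Counting Directions}
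\label{sec:accuracy}

The last layer of Resample is never tested, so we must show that it stays empty. Let $\xi_{\ell,i}$ be the noise in the measurement of the $i$th direction to enter layer $\ell$. We may draw these variables in advance, as an array of independent $\mathcal N(0,\sigma^2)$ variables.

The number of directions that enter a layer is influenced by the analyst, and may depend on the noise in an arbitrary way. We therefore control all of its possible values at once, using a backward submartingale. Dwork, Su, and Zhang \cite{DSZ} handle an adversarially determined number of false discoveries in the same way.

\begin{lemma}\label{lem:backward}
For each $\ell$, with probability at least $1-\sqrt2\,\ee^{-\Lambda/2}$,
\begin{equation}\label{eq:noise}
\xi_{\ell,1}^2+\cdots+\xi_{\ell,k}^2\le2\Lambda\sigma^2k\qquad\text{for all }k\ge1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $A_k=(\xi_{\ell,1}^2+\cdots+\xi_{\ell,k}^2)/(k\sigma^2)$. By exchangeability, $\E(A_k\mid A_{k+1},A_{k+2},\ldots)=A_{k+1}$. Thus $\ee^{A_k/4}$ is a nonnegative backward submartingale. Doob's maximal inequality gives
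\[
\P\Big(\sup_{k\ge1}A_k>2\Lambda\Big)\le\ee^{-\Lambda/2}\E\ee^{A_1/4}=\sqrt2\,\ee^{-\Lambda/2}.\qedhere
\]
\end{proof}

Call a run of Resample \emph{regular} if no test misfires and \eqref{eq:noise} holds for every layer. The rest of the analysis is deterministic.

\begin{proposition}\label{prop:accuracy}
In a regular run, every estimate returned by Resample satisfies
\[
|\ip v{\hat y}-\ip v{Rx}|\le\tfrac32\Lambda\sigma\sqrt L\,\|v\|_2 .
\]
\end{proposition}

\begin{proof}
Write $\eta=\hat y-Rx$, and let $m_\ell$ be the number of directions that have entered layer $\ell$ so far. When the $i$th of these enters, $\|\Pi_\ell\eta\|_2^2$ increases by $\xi_{\ell,i}^2$. When a direction $w$ leaves layer $\ell$, it decreases by $\ip w\eta^2$, evaluated before the noise is redrawn. This decrease is at least $\Lambda^2\sigma^2/4$, because the test did not misfire. Nothing else changes $\Pi_\ell\eta$. Therefore, at all times,
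\[
0\le\|\Pi_\ell\eta\|_2^2\le\sum_{i\le m_\ell}\xi_{\ell,i}^2-\frac{\Lambda^2\sigma^2}{4}m_{\ell+1}
\le2\Lambda\sigma^2m_\ell-\frac{\Lambda^2\sigma^2}{4}m_{\ell+1}.
\]
Since $\Lambda\ge16$, this gives $m_{\ell+1}\le m_\ell/2$. Hence $m_L\le D/2^{L-1}<1$, and $H_L=\{0\}$ throughout.

Now consider a request $v$ and a layer $\ell<L$. If the test at this layer fires, the direction of $\Pi_\ell v$ is removed, so the new projection of $v$ is zero. If the test returns $0$, then $|\ip w\eta|\le3\Lambda\sigma/2$. In both cases, and also when no test is made, iteration $\ell$ ends with
\[
|\ip{\Pi_\ell v}{\eta}|\le\tfrac32\Lambda\sigma\|\Pi_\ell v\|_2 .
\]
The later iterations for this request change neither $H_\ell$ nor $\Pi_\ell\eta$. Summing over $\ell$ and using $\sum_\ell\|\Pi_\ell v\|_2\le\sqrt L\,\|v\|_2$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:euclid}]
Run Resample with $D=\min\{d,T\}$, with $\Lambda=16+2\log(TL/\beta)$, and with $\sigma$ given by \eqref{eq:sigma} for $B=2L$. When $q_t$ is not in the row space of $R$, append the normalized component of $q_t$ orthogonal to that space. The rows of $R$ are then orthonormal, and $q_t=R^\top v$ for $v=Rq_t$, which has norm $\|q_t\|_2$. Answer with the estimate of $\ip v{Rx}$.

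Privacy follows from Lemmas~\ref{lem:privacy} and~\ref{lem:charge}. There are at most $TL$ tests. By \eqref{eq:misfire} and Lemma~\ref{lem:backward}, the run is regular except with probability $(3TL+\sqrt2L)\ee^{-\Lambda/2}\le\beta$. Proposition~\ref{prop:accuracy} then gives the error bound.
\end{proof}

\section{Factorizing the Queries Online}
\label{sec:factor}

To use Resample on a histogram, we write each query as $q=R^\top v$. The columns of $R$ must have norm at most $1$, the vector $v$ should be short, and rows may be added to $R$ but never changed. This is the online factorization problem of \cite{NTU}. We need a solution whose cost depends only on subdeterminants, and we give one here. It does not read the database.

\subsection{Developing Factor}

Let $J=\lceil\log_2N\rceil+1$ and $K=J+1$, so that $2^J\ge2N$. Factor (Algorithm~\ref{alg:factor}) has a parameter $\kappa\ge2$ and keeps the following state:
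\begin{itemize}
\item column weights $p\in[1,\infty)^N$, initially all $1$, with total $W=\sum_up_u$;
\item for each scale $j=0,\ldots,J$, a subspace $V_j\subset\R^N$, initially $\{0\}$;
\item for each scale $j$, a matrix $R_j$, initially the $N\times N$ identity, and $G_j=R_j^\top R_j$.
\end{itemize}
The matrix $R$ consists of the rows of all the $R_j$, listed in order of creation and divided by $\sqrt{5K}$. Write
\[
\|r\|_p^2=\sum_up_ur_u^2,\qquad F_j(r)=\|r\|_p^2+2^j\|r\|_\infty^2 .
\]
The subspaces approximate the query at successively finer scales. The weights grow on heavily used columns, which steers later rows away from them.

\begin{algorithm}[ht]
\caption{The Factor Procedure}\label{alg:factor}
\begin{algorithmic}[1]
\REQUIRE a query $q\in[-1,1]^N$
\ENSURE a vector $v$ with $q=R^\top v$, or failure
\LOOP
\STATE if $W>2N$, report failure and stop
\STATE for each $j$, let $r_j$ minimize $F_j$ over $q/\kappa+V_j$
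\STATE set $g_0=r_0$, and $g_j=r_j-r_{j-1}$ for $1\le j\le J$
\IF{$F_j(r_j)>2^j$ for some $j$}
\STATE (\emph{extension}) for one such $j$, find a probability vector $z$ with $\|r\|_{p+2^jz}^2>2^j$ for all $r\in q/\kappa+V_j$; replace $p$ by $p+2^jz$, and $V_j$ by $V_j+\R q$
\ELSIF{$g_j^\top G_j^{-1}g_j>1$ for some $j\ge1$}
\STATE (\emph{insertion}) for one such $j$, append the row $g_j$ to $R_j$; multiply each $p_u$ by $1+g_j(u)^2/4$
\ELSE
\STATE return the vector $v$ whose block for $R_j$ is $\kappa\sqrt{5K}\,R_jG_j^{-1}g_j$
\ENDIF
\ENDLOOP
\end{algorithmic}
\end{algorithm}

The vector $z$ in an extension exists by the minimax theorem. Indeed, $F_j(r)$ is the maximum of $\|r\|^2_{p+2^jz}$ over probability vectors $z$, and this expression is convex in $r$ and affine in $z$.

\begin{lemma}\label{lem:factor}
Each call to Factor terminates. Initially, and after each call that does not fail, $R$ has at most $(K+4)N$ rows and its columns have Euclidean norm at most $1$. A returned vector satisfies $q=R^\top v$ and $\|v\|_2\le3\kappa K$.
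\end{lemma}

\begin{proof}
An extension at scale $j$ increases $W$ by $2^j$. If no extension applies, then $\|r_j\|_p^2\le2^j$ and $\|r_j\|_\infty\le1$ for all $j$, and so
\begin{equation}\label{eq:g}
\|g_j\|_\infty\le2,\qquad\|g_j\|_p^2\le4\cdot2^j .
\end{equation}
An insertion at scale $j$ increases $W$ by $\|g_j\|_p^2/4$. This is at most $2^j$. It also exceeds $1/4$, because $\|g_j\|_p^2\ge\|g_j\|_2^2\ge g_j^\top G_j^{-1}g_j>1$. Hence the loop terminates, and at most $4N$ rows have been inserted as long as $W\le2N$.

We have $1+y\ge2^y$ on $[0,1]$. By \eqref{eq:g}, the inserted rows $g$ therefore satisfy
\[
2^{\sum_gg(u)^2/4}\le p_u\le2N\le2^J
\]
after a successful call. The squared norm of column $u$ of $R$ is thus at most $(K+4J)/(5K)\le1$.

While $W\le2N$, we have $F_J(q/\kappa)\le(2N+2^J)/\kappa^2\le2^J$. So $V_J$ is never extended, and $\sum_jg_j=r_J=q/\kappa$. It follows that $R^\top v=\kappa\sum_jg_j=q$. On return, $g_j^\top G_j^{-1}g_j\le1$ for $j\ge1$. The same holds for $j=0$, since $G_0=I$ and $\|g_0\|_2^2\le F_0(r_0)\le1$. Hence
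\[
\|v\|_2^2=5K\kappa^2\sum_jg_j^\top G_j^{-1}g_j\le5\kappa^2K^2.\qedhere
\]
\end{proof}

\subsection{Controlling the weights by determinants}

A failure of Factor certifies that the queries have a large subdeterminant. The count of insertions in the proof below is the usual determinant argument for online row selection; see \cite{CMP}.

\begin{proposition}\label{prop:nofail}
Suppose that Factor is called on the rows of a matrix $Q$ in turn, and that $Q$ has at most $s$ rows. If $\kappa\ge5K\Delta_s(Q)$, then no call fails.
\end{proposition}

\begin{proof}
Suppose otherwise, and consider the state at the first moment when $W>2N$. Each step adds at most $2^J$ to $W$, so $W\le2^{J+1}$. Let $k_j$ and $h_j$ be the numbers of extensions and insertions made at scale $j$, and write $\Delta=\Delta_s(Q)$.

We first bound $k=k_j=\dim V_j$, assuming it is positive. Let $A$ be the $k\times N$ matrix whose rows are the vectors $q/\kappa$ used to extend $V_j$, in order, and let $P=\operatorname{diag}(p)$. Under the weights set by its extension, each row had squared distance greater than $2^j$ from the span of the preceding rows. Weights only increase, so this remains true under the present weights. The Gram determinant is the product of these squared distances. By the Cauchy--Binet formula,
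\[
2^{jk}<\det(APA^\top)=\sum_{|S|=k}\det(A_S)^2\prod_{u\in S}p_u
\le\Big(\frac\Delta\kappa\Big)^{2k}\frac{W^k}{k!}
\le\Big(\frac{\ee\Delta^2W}{\kappa^2k}\Big)^k .
\]
Here $A_S$ consists of the columns in $S$, and we used $k\le s$. Consequently,
\begin{equation}\label{eq:kj}
2^jk_j\le\frac{\ee W}{25K^2}\qquad\text{for every }j .
\end{equation}

Next we bound $h_j$ for $j\ge1$. An insertion multiplies $\det G_j$ by $1+g_j^\top G_j^{-1}g_j>2$, so $\det G_j\ge2^{h_j}$. Every row inserted at scale $j$ lies in $V_{j-1}+V_j$. Thus $G_j-I$ has rank at most $k_{j-1}+k_j$. Its trace is at most $4(W-N)$, since inserting $g$ adds at least $\|g\|_2^2/4$ to $W$. Each eigenvalue of $G_j$ is therefore at most $4W\le2^{J+3}$, and
\[
h_j\le(J+3)(k_{j-1}+k_j).
\]

Finally, a step at scale $j$ adds at most $2^j$ to $W$. Using \eqref{eq:kj} and $K+3J(J+3)\le4K^2$, we obtain
\[
W-N\le\sum_{j=0}^J2^jk_j+\sum_{j=1}^J2^jh_j
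\le\big(K+3J(J+3)\big)\frac{\ee W}{25K^2}\le\frac{4\ee}{25}W<\frac W2 .
\]
This contradicts $W>2N$.
\end{proof}

\section{Privacy and Accuracy of AdaptiveRelease}
\label{sec:main}

Passing every query through Factor and then Resample would give an error bound in terms of subdeterminants of all sizes. Theorem~\ref{thm:main} involves only sizes up to $\eps n$. To achieve this, we let Factor retain a query only when a public guess $\hat x$ fails to predict the part of the query that needs new rows. The guess is then improved, as in private multiplicative weights \cite{HR}. We use the multiplicative update of \cite{CMS}, whose second-order bound exploits the small column norms of $R$.

Set
\[
D=(K+4)N,\qquad L=\lfloor\log_2D\rfloor+2,\qquad B=2KL,\qquad\Lambda=16+2\log\frac{TKL}{\beta},
\]
and define $\sigma$ by \eqref{eq:sigma}. Note that $K\le L\le C\log N$, and that $\sigma\ge8K/\eps$.

The mechanism runs in phases $i=0,1,\ldots$. To \emph{start phase $i$}, set $\kappa=5K2^i$ and $\rho=3\kappa K$. Create new instances of Factor and Resample, and append the initial rows of $R$ to Resample. Also set $\pi_0=\pi_1=\cdots=\pi_N=1$. At all times the guess is
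\[
\hat x_u=\frac{n\pi_u}{\pi_0+\cdots+\pi_N},\qquad u\in[N].
\]

\begin{algorithm}[ht]
\caption{The AdaptiveRelease Procedure}\label{alg:main}
\begin{algorithmic}[1]
\REQUIRE database $x$, parameters $N,n,T,\eps,\delta,\beta$, and queries arriving one at a time
\ENSURE an answer to each query
\STATE start phase $0$
\FOR{$t=1$ to $T$}
\STATE call Factor on $q_t$; while the call fails, start the next phase and call it again
\STATE write the result as $q_t=R_{\rm old}^\top v_{\rm old}+R_{\rm new}^\top v_{\rm new}$, where $R_{\rm new}$ holds the rows created by this call
\STATE set $b=R_{\rm new}^\top v_{\rm new}/\rho$ and $\zeta=\test(b,\ip b{\hat x})$
\IF{$\zeta=0$}
\STATE restore Factor to its state before the call
\STATE output $\rho\ip b{\hat x}$ plus Resample's estimate for $v_{\rm old}$
\ELSE
\STATE (\emph{retain} $q_t$) keep the new state of Factor, and append the rows of $R_{\rm new}$ to Resample
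\STATE multiply $\pi_u$ by $1+\zeta b(u)/2$ for each $u\in[N]$
\STATE output Resample's estimate for $(v_{\rm old},v_{\rm new})$
\ENDIF
\ENDFOR
\end{algorithmic}
\end{algorithm}

We call the test in line 5 the \emph{outer test}. Since $\|v_{\rm new}\|_2\le\rho$, the Cauchy--Schwarz inequality bounds $b(u)^2$ by the squared norm of column $u$ of $R_{\rm new}$. By Lemma~\ref{lem:factor}, on every transcript and for every $u$,
\begin{equation}\label{eq:b}
|b(u)|\le1\ \text{ in each round},\qquad
\sum_{\text{rounds retained in a phase}}b(u)^2\le1 .
\end{equation}

\begin{lemma}\label{lem:retained}
If no outer test misfires, then each phase retains at most $\lfloor\eps n\rfloor-1$ queries.
\end{lemma}

\begin{proof}
Suppose that the phase has retained $U$ queries. Let $b_k,\zeta_k,\hat x^k$ be the values used in the outer test of the $k$th of them. Put $b_k(0)=0$ and $x_0=n-\|x\|_1$. The $k$th update multiplies $\pi_0+\cdots+\pi_N$ by $1+\zeta_k\ip{b_k}{\hat x^k}/(2n)$. We use $y-y^2\le\log(1+y)\le y$ for $|y|\le1/2$, together with \eqref{eq:b}. For each $0\le u\le N$, this gives
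\[
\frac12\sum_k\zeta_kb_k(u)-\frac14\le\log\pi_u\le\log(N+1)+\frac1{2n}\sum_k\zeta_k\ip{b_k}{\hat x^k}.
\]
Multiplying by $2x_u$ and summing over $u$ yields
\[
\sum_k\zeta_k\ip{b_k}{x-\hat x^k}\le2n\big(\log(N+1)+\tfrac14\big)\le2nK .
\]
Each term on the left is at least $\Lambda\sigma/2\ge64K/\eps$, because its test did not misfire. Hence $U\le\eps n/32$. As $U$ is an integer and $\eps n\ge1$, it follows that $U\le\lfloor\eps n\rfloor-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Hadamard's inequality gives $|\det A|^{1/k}\le\sqrt k\le\sqrt N$ for every $k\times k$ submatrix $A$ of a query matrix. By Proposition~\ref{prop:nofail}, a phase with $2^i\ge\sqrt N$ never fails. So there are at most $K$ phases on every transcript.

We begin with privacy. For distinct neighbors, $x-x'$ is a coordinate vector up to sign, and Lemma~\ref{lem:factor} gives $\|R(x-x')\|_2\le1$ for the matrix held by Resample. In one phase, Resample contributes at most $2L-1$ to the sum in Lemma~\ref{lem:privacy}, by Lemma~\ref{lem:charge}. The outer tests contribute at most $1$, by \eqref{eq:b}. The same two statements show that every operation has $|\ip f{x-x'}|\le1$. The total over all phases is at most $2KL=B$, so Lemma~\ref{lem:privacy} applies.

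We turn to accuracy. Each round makes at most $L$ tests, and there are at most $KL$ layers over all phases. By \eqref{eq:misfire} and Lemma~\ref{lem:backward}, except with probability
\[
(3TL+\sqrt2KL)\,\ee^{-\Lambda/2}\le\beta,
\]
no outer test misfires and every run of Resample is regular. Assume that this is so.

Suppose that phase $i$ fails in some round $t'\le t$. Its instance of Factor then behaves as if it had been called only on the retained queries, followed by $q_{t'}$. By Lemma~\ref{lem:retained}, these are at most $s$ rows of $Q_t$. Proposition~\ref{prop:nofail} implies that $2^i<\Delta_s(Q_t)$. The phase in which $q_t$ is answered therefore has
\[
\rho\le30K^2\max\{1,\Delta_s(Q_t)\}.
\]

If $q_t$ is retained, Proposition~\ref{prop:accuracy} bounds the error by $\frac32\Lambda\sigma\sqrt L\rho$. If it is not, then
\[
\ip{q_t}x=\ip{v_{\rm old}}{R_{\rm old}x}+\rho\ip bx .
\]
The first term is estimated with the same error bound. The second is estimated with error at most $\frac32\Lambda\sigma\rho$, because the outer test returned $0$. In both cases,
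\[
|a_t-\ip{q_t}x|\le90\,\Lambda\sigma\sqrt L\,K^2\max\{1,\Delta_s(Q_t)\}.
\]
It remains to substitute $K\le L\le C\log N$, $\Lambda\le C\log(TN/\beta)$, and $\sigma\le C\log N\log(1/\delta)/\eps$.
\end{proof}

Each round uses a number of arithmetic operations, random draws, and convex quadratic programs that is polynomial in $N$. The mechanism never computes $\Delta_s$.

\subsection{Examples}

The same mechanism gives all of the following bounds, without being told which case it is in. The notation $\widetilde O$ hides the logarithmic factors of Theorem~\ref{thm:main}.

\begin{example}[Sparse queries]
Suppose that each query is supported on at most $r$ elements of the universe. Hadamard's inequality gives $\Delta_s\le\sqrt r$, so the error is $\widetilde O(\sqrt r/\eps)$. A noisy histogram achieves this for fixed queries, but an adaptive analyst can force it to have error of order $r/\eps$. When $n,T\ge r^2$ and $\eps$ is constant, the general bounds $\sqrt n$ and $\sqrt T$ do not improve on $r$.
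\end{example}

\begin{example}[Intervals in an unknown order]
Suppose that the queries asked are indicators of intervals in some ordering of the universe. The ordering is not known to the mechanism and may depend on its answers. Interval matrices are totally unimodular, so $\Delta_s\le1$ and the error is $\widetilde O(1/\eps)$.
\end{example}

\begin{example}[Arbitrary queries]
Hadamard's inequality always gives $\Delta_s\le\sqrt{\min\{\eps n,T,N\}}$. Up to logarithmic factors, this recovers the $\sqrt{n/\eps}$ error of private multiplicative weights and the $\sqrt T/\eps$ error of independent noise.
\end{example}

\section{Discussion}
\label{sec:discussion}

For linear queries under approximate differential privacy, neither the order of arrival nor adaptivity costs more than a polylogarithmic factor in error. Offline upper bounds for a family of such queries therefore transfer to the adaptive model, even when the family is far too large for all of its answers to be released.

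Several questions remain. First, our general comparison involves $\log N$. It does not exclude a separation between the online and adaptive models over universes of exponential size. Theorem~\ref{thm:euclid} avoids this dependence for families with a known factorization, but we do not know whether it can be avoided for all families. Second, we have not tried to optimize the logarithmic factors. In Theorem~\ref{thm:euclid}, it would be interesting to know whether the non-adaptive rate $\sqrt{\log T}$ can be matched exactly. Third, our accounting relies on squared sensitivities, and so on $\delta>0$. We do not know whether an analogue of Corollary~\ref{cor:opt} holds for pure differential privacy.

\appendix
\section{Proofs}

This appendix contains the two proofs omitted from the main text.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We may assume that $\Delta=\Delta_s(Q)$ is positive. Let $A$ be a $k\times k$ submatrix with $k\le s$ and $|\det A|=\Delta^k$, and let $\mu_1\ge\cdots\ge\mu_k$ be its singular values.

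We first show that most of these singular values are large. The $r$th elementary symmetric polynomial of the $\mu_i^2$ is the sum of the squared $r\times r$ minors of $A$. Each of these minors is at most $\Delta^r$ in absolute value, so $\mu_1\cdots\mu_r\le\binom kr\Delta^r$ for $0\le r\le k$. Take $j=\lfloor k/8\rfloor$ and $r=k-j-1$. Then
\[
\mu_{k-j}^{\,j+1}\ge\mu_{k-j}\cdots\mu_k\ge\frac{\Delta^{j+1}}{\binom k{j+1}}\ge\Big(\frac{(j+1)\Delta}{\ee k}\Big)^{j+1},
\]
and hence $\mu:=\mu_{k-j}\ge\Delta/(8\ee)$. Let $\Pi$ project onto the span of the first $k-j$ right singular vectors, so that $\|\Pi z\|_2\le\|Az\|_2/\mu$ for all $z$.

Let $M=\lfloor1/\eps\rfloor\ge1/(2\eps)$. Draw $X$ uniformly from $\{0,M\}^k$, and regard it as a database supported on the columns of $A$. It has at most $kM\le n$ records. Suppose that a private mechanism has error at most $\alpha$ with probability at least $0.95$, and let $Y$ be its answers to the rows of $A$. Let $X'\in\{0,M\}^k$ minimize $\|AX'-Y\|_\infty$, and put
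\[
\widehat X=\Pi X'+(I-\Pi)\E X .
\]
When the mechanism is accurate, $\|A(X'-X)\|_2\le2\alpha\sqrt k$. In every case $\|X'-X\|_2^2\le kM^2$. Since $X$ has covariance $M^2I/4$,
\begin{equation}\label{eq:upperrisk}
\E\|\widehat X-X\|_2^2=\E\|\Pi(X'-X)\|_2^2+\frac{jM^2}4\le\frac{4k\alpha^2}{\mu^2}+\frac{kM^2}{20}+\frac{kM^2}{32}.
\end{equation}

Privacy gives a bound in the other direction. Fix a coordinate $u$, and let $P_0,P_1$ be the laws of $Y$ given $X_u=0$ and $X_u=M$. Applying the definition of privacy $M$ times gives $P_0(\mathcal E)\le\ee P_1(\mathcal E)+\delta'$ with $\delta'=\ee M\delta\le\ee/100$. Likewise, $1-P_1(\mathcal E)\le\ee(1-P_0(\mathcal E))+\delta'$. Adding these shows that the total variation distance between $P_0$ and $P_1$ is at most $(\ee-1+2\delta')/(\ee+1)<1/2$. Since $y^2+(y-M)^2\ge M^2/2$ for all $y$,
\[
\E(\widehat X_u-X_u)^2=\frac12\int\widehat X_u^2\,dP_0+\frac12\int(\widehat X_u-M)^2\,dP_1\ge\frac{M^2}8 .
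\]
Summing over $u$ and comparing with \eqref{eq:upperrisk} gives
\[
\frac{4\alpha^2}{\mu^2}\ge\Big(\frac18-\frac1{20}-\frac1{32}\Big)M^2\ge\frac{M^2}{25}.
\]
Thus $\alpha\ge M\mu/10\ge\Delta/(160\,\ee\,\eps)\ge\Delta/(500\,\eps)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:privacy}]
Fix a deterministic analyst and let $\lambda=2\log(1/\delta)/\eps$. Then $1\le\lambda\le\sigma/4$. Condition on the transcript before an operation with vector $f$, and put $\theta=\ip f{x-x'}/\sigma$, so that $|\lambda\theta|\le1/4$. Let $Z$ be the log-likelihood ratio of the outcome under $x$ against $x'$, and let $\chi$ indicate that the operation is charged. We claim that
\begin{equation}\label{eq:step}
\E_x\exp\big(\lambda Z-3\lambda^2\theta^2\chi\big)\le1 .
\end{equation}

For a measurement, $\chi=1$ and $Z\sim\mathcal N(\theta^2/2,\theta^2)$. Hence $\E_x\ee^{\lambda Z}=\ee^{\lambda(\lambda+1)\theta^2/2}\le\ee^{\lambda^2\theta^2}$, which proves \eqref{eq:step}.

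For a test, $\chi=\zeta^2$ and $Z=\zeta\theta+\log\E_x\ee^{-\zeta\theta}$. With $\omega=\lambda\zeta\theta$, the left side of \eqref{eq:step} equals
\[
\E_x\big[\ee^{\omega-3\omega^2}\big]\cdot\big(\E_x\ee^{-\omega/\lambda}\big)^\lambda .
\]
Since $|\omega|\le1/4$, the number $y=\omega-\omega^2$ satisfies $|y|\le\frac54|\omega|\le\frac12$. Hence $\log(1+y)\ge y-y^2\ge\omega-3\omega^2$, that is,
\[
\ee^{\omega-3\omega^2}\le1+\omega-\omega^2 .
\]
We also have $\ee^{-\omega/\lambda}\le1-\omega/\lambda+\omega^2/\lambda^2$. The product above is therefore at most
\[
\exp\big(\E_x[\omega-\omega^2]+\E_x[-\omega+\omega^2/\lambda]\big)\le1 ,
\]
which proves \eqref{eq:step} for a test.

Let $Z_{\rm tot}$ be the log-likelihood ratio of the whole transcript, which is the sum of the variables $Z$. On every transcript, the sum of $\theta^2\chi$ is at most $B/\sigma^2$. Iterating \eqref{eq:step} gives $\E_x\ee^{\lambda Z_{\rm tot}}\le\ee^{3\lambda^2B/\sigma^2}$. By \eqref{eq:sigma}, $3\lambda^2B/\sigma^2\le\log(1/\delta)$, so Markov's inequality yields
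\[
\P_x(Z_{\rm tot}>\eps)\le\exp\big(-\lambda\eps+\log(1/\delta)\big)=\delta .
\]
Finally, for every event $\mathcal E$,
\[
\P_x(\mathcal E)\le\P_x(\mathcal E,\ Z_{\rm tot}\le\eps)+\delta\le\ee^\eps\P_{x'}(\mathcal E)+\delta .\qedhere
\]
\end{proof}

\end{document}
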